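\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}

\title{Complete curves on pseudoconcave varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an effective divisor of numerical dimension zero is negative definite on a
general complete intersection surface in a suitable blow up. It follows that over $\Fp$
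a quasi-projective variety is connected by complete curves as soon as its line bundles have
finite dimensional spaces of sections. We use this to answer over $\Fp$, up to numerical
equivalence, Hartshorne's question whether a multiple of a curve with ample normal bundle
moves. Over $\mathbb C$ we obtain the numerical statement up to a bounded error.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Our ground field $k$ is algebraically closed.
Let $X$ be a smooth projective variety of dimension at least $2$ and let $C\subset X$ be a
smooth irreducible curve with ample normal bundle. Hartshorne conjectured that a large
multiple of a subvariety with ample normal bundle moves in a large algebraic family,
\cite[III.4.4]{Har70}. This is false for surfaces, by Fulton and Lazarsfeld \cite{FL82},
but for curves it is open. Campana and Flenner proved it for the zero section of a vector
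bundle, \cite{CF90}.

For a general pair $(X,C)$, attention has turned to the numerical class of $C$.
In characteristic zero Ottem showed that $[C]$ is big and that only finitely many prime
divisors are disjoint from $C$, \cite{Ott16}, and Lau showed that $[C]$ lies in the closed
cone of movable curves, \cite{Lau19}. See also \cite{Pet12}, \cite{Lau18}, \cite{Wu26}.
Whenever some divisor is disjoint from $C$, however, $[C]$ lies on the boundary of the
movable cone. The duality theorem of \cite{BDPP13} then approximates the ray through $[C]$
by moving curves, but does not put any moving curve on it.

Our first result produces such curves, for every pair $(X,C)$ over $\Fp$:

\begin{theorem}\label{t_hartshorne}
Let $k=\Fp$. Only finitely many prime divisors of $X$ are disjoint from $C$.
Let $Z\subset X-C$ be a closed subset of $X$ containing them, and let $\Sigma\subset X-Z$
be a finite set.

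Then there is an irreducible projective curve $\Gamma$ with
$\Sigma\subset\Gamma\subset X-Z$ whose numerical class is a positive multiple of $[C]$.
Such curves exist in families of arbitrarily large dimension.
\end{theorem}

By an example of Totaro, ample cannot be weakened to nef here, see Remark \ref{r_totaro}.
Over the complex numbers we reach the multiples of $[C]$ up to an error which does not grow
with the multiple:

\begin{theorem}\label{t_complex}
Let $k=\mathbb C$. There are an integer $m>0$ and a $1$-cycle $\beta$ such that, for every
integer $l\geq 0$, the class $lm[C]+[\beta]$ is the class of a covering family of curves
on $X$.
\end{theorem}

A curve as in Theorem \ref{t_hartshorne} has to avoid a divisor, so the real problem is to
find complete curves on an open variety. Call a quasi-projective variety $U$
\emph{pseudoconcave} if $H^0(U,L)$ is finite dimensional for every line bundle $L$.

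\begin{theorem}\label{t_complete}
Let $U$ be a pseudoconcave variety of positive dimension over $\Fp$.
Then every finite subset of $U$ lies on an irreducible complete curve in $U$.
\end{theorem}

This fails over $\mathbb C$, see Example \ref{e_cubic}. When $U$ is fibred over a projective
curve, a horizontal complete curve is an algebraic point of the generic fibre satisfying a
condition at every place. Thus Theorem \ref{t_complete} is a relative of the
Fekete--Szeg\H{o} theorem on curves, \cite{Rum89}, and of the theorem of Rumely and
Moret-Bailly, \cite{MB89}, in which one place is left free. It has the following consequence:

\begin{corollary}\label{c_subvariety}
Let $U$ be a smooth quasi-projective variety over $\Fp$ which contains a smooth projective
subvariety of positive dimension with ample normal bundle. Then every finite subset of $U$
lies on an irreducible complete curve in $U$.
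\end{corollary}

All of these statements come from a single theorem, valid in every characteristic.
If $D$ is an effective divisor on a smooth projective variety $Y$, then $Y-D$ is
pseudoconcave exactly when $D$ has numerical dimension zero in the sense of Nakayama,
\cite{Nak04}. On a surface this means that $D$ is negative definite. We show that the
negativity survives in higher dimension:

\begin{theorem}\label{t_negativity}
Let $Y$ be a smooth projective variety of dimension $n\geq 2$ and let $D$ be an effective
divisor such that $U=Y-D$ is pseudoconcave. There are a projective birational morphism
$Y'\to Y$, which is an isomorphism over $U$, and an ample $\mathbb Q$-divisor $H$ on $Y'$
with the following property.

Let $\Sigma\subset U$ be finite, let $m$ be sufficiently large and divisible, and let $T$ be
the intersection of $n-2$ general members of $|mH|$ containing $\Sigma$. Then on any
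resolution of the surface $T$ the preimage of $D$ is negative definite.
\end{theorem}

Here is an outline of the proof. Let $A$ be very ample on $Y$. The sections of $bA$ on $U$
define a nef divisor $P_b$ on a blow up of $Y$, and the orthogonality estimate of
\cite{BDPP13} shows that $P_b^{n-1}\cdot D\to 0$. So on a surface cut out by $P_b$ the
boundary is almost orthogonal to a big and nef class. This is not enough to apply the Hodge
index theorem. The blow up acquires new boundary components as $b$ grows, and a few of them,
of very small degree, might support a nef divisor. To exclude this we
\begin{enumerate}
\item show that the $P_b$ converge uniformly, measured against $D$,
\item regard a nef divisor supported on the boundary as a function of controlled Dirichlet
energy on the dual graph, and
\item prove by integration by parts that such a function is controlled by its values on one
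fixed blow up.
\end{enumerate}
These steps are carried out in Sections \ref{s_poles}, \ref{s_parts} and \ref{s_negativity}.
Over $\Fp$, Artin's contraction theorem turns negativity into complete curves. To prescribe
their class we work on a torus torsor over $X-Z$, whose pseudoconcavity comes from
Hartshorne's count of sections along $C$.

We should be clear about what is not proved. Hartshorne's conjecture asks that the cycle $mC$
itself deform, and this remains open in every characteristic: our curves are only
numerically equivalent to multiples of $C$. Also, each family constructed in
Theorem \ref{t_hartshorne} sweeps out a surface. These surfaces cover $X-Z$, but we do not
bound the degrees of the curves as the surface varies.

\section{Set up and basic results}

Varieties are integral. We use one symbol for a $\mathbb Q$-Cartier divisor and for its pull
backs. An alteration is a projective, surjective and generically finite morphism of
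varieties.

\begin{defn}
A curve on a smooth projective surface is {\bf negative definite} if the intersection matrix
of its components is negative definite.

A {\bf covering family of curves} on $X$ is a flat projective family of integral curves
$\Gamma_s$ over a variety, with a dominant morphism $h$ from its total space to $X$.
Its class is that of $h_*\Gamma_s$.
\end{defn}

\begin{lemma}\label{l_concave}
Let $A$ be an ample line bundle on a quasi-projective variety $U$, and suppose that
$H^0(U,jA)$ is finite dimensional for all $j>0$. Then $U$ and all of its alterations are
pseudoconcave.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be a torsion free coherent sheaf on $U$. For $j\gg0$ the sheaf
$\mathcal G^*(jA)$ is globally generated, so
$\mathcal G\subset\mathcal G^{**}\subset\cO(jA)^{\oplus r}$ for some $r$.
Hence $H^0(U,\mathcal G)$ is finite dimensional. The direct image of a line bundle under an
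alteration is such a sheaf.
\end{proof}

\begin{lemma}\label{l_matrix}
Let $M$ be a real symmetric matrix whose off-diagonal entries are non-negative.
\begin{enumerate}
\item If $M$ is not negative definite, there is a vector $f\neq0$ such that all entries of
$f$ and of $Mf$ are non-negative.
\item If $M$ is negative definite, all entries of $-M^{-1}$ are non-negative.
\end{enumerate}
\end{lemma}
\begin{proof}
For $c\gg0$ the matrix $M+cI$ has non-negative entries. By the Perron--Frobenius theorem the
largest eigenvalue of $M$ has a non-negative eigenvector, which gives (1). For (2), write
$-M^{-1}=\int_0^\infty e^{-cx}e^{x(M+cI)}dx$.
\end{proof}

\subsection{Results we quote}
The following hold in any characteristic, except for the last.

\medskip\noindent
{\it Alterations}, \cite[Theorems 4.1 and 7.3, Corollary 7.4]{dJ96}.
A projective variety has a smooth alteration. It also has an alteration, purely inseparable
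on function fields, whose source is the quotient of a smooth variety by a finite group.
This source is normal and $\mathbb Q$-factorial.

\medskip\noindent
{\it Bertini's theorem}, \cite[Th\'eor\`eme 6.10]{Jou83}.
If the image of a morphism from a variety to a projective space has dimension $>r$, then the
preimage of a general linear space of codimension $r$ is irreducible of codimension $r$.

\medskip\noindent
{\it Siu's inequality}, \cite[2.2.15, 2.2.33]{Laz04}.
If $L,M$ are nef $\mathbb Q$-Cartier divisors on a projective variety of dimension $n$, then
$\vol(L-M)\geq L^n-nL^{n-1}\cdot M$. The proof given there does not use the characteristic.

\medskip\noindent
{\it Fujita's theorem}, \cite{Fuj83}, combined with Castelnuovo--Mumford regularity.
On a projective variety there is a Cartier divisor $R$ such that $R+P$ is base point free for
every nef Cartier divisor $P$.

\medskip\noindent
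{\it Artin's theorem}, \cite[Theorem 2.9]{Art62}.
Let $B$ be a negative definite curve on a smooth projective surface $S$ over $\Fp$.
There is a morphism $S\to S_0$ to a normal projective surface which maps $B$ to a finite set
and is an open immersion on $S-B$.

\section{Poles along the boundary}\label{s_poles}

Let $Y$, $D$ and $U$ be as in Theorem \ref{t_negativity}. We may assume $D\neq0$.
Fix a very ample divisor $A$ on $Y$ and an integer $t>0$ such that $(t-n)A-K_Y$ is ample.

Let $v$ be a real valuation of $k(Y)$ which is trivial on $k$. For a rational section $s$ of
a line bundle we compute $v(s)$ in a trivialization at the centre of $v$. Put
\[
\phi_j(v)=\frac1j\max\{-v(s): 0\neq s\in H^0(U,jA)\}.
\]
This number is finite since $U$ is pseudoconcave, and non-negative since $A$ is base point
free. The sequence $j\phi_j(v)$ is superadditive, so $\phi_j(v)$ converges to
$\phi(v)=\sup_j\phi_j(v)\in[0,\infty]$.

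\subsection{Uniform convergence}
The method of the next lemma is that of \cite{DEL00}, as it is used for envelopes in
\cite{BFJ16}. For the positive characteristic counterpart see \cite{Mus13}.

\begin{lemma}\label{l_uniform}
For every $v$ and every $b>t$ we have $\phi(v)\leq\frac{b}{b-t}\phi_b(v)$.
\end{lemma}
\begin{proof}
Put $j=b-t$. It is enough to show, for arbitrarily large $q$, that every non-zero
$s\in H^0(U,qjA)$ satisfies
\begin{equation}\label{e_pole}
-v(s)\leq qb\,\phi_b(v).
\end{equation}

Suppose that $k$ has characteristic $p$. Let $q=p^e$ and let $F:Y\to Y$ be the $e$-th
iterate of Frobenius. The sheaf $F_*\cO_Y$ is locally free, with dual
$F_*\cO_Y((1-q)K_Y)$. For $1\leq i\leq n$ and $e\gg0$, Serre vanishing gives
\[
H^i\big(Y,(F_*\cO_Y)^*((t-i)A)\big)=H^i\big(Y,K_Y+q((t-i)A-K_Y)\big)=0.
\]
So $(F_*\cO_Y)^*(tA)$ is $0$-regular, hence globally generated. Dualizing and twisting by
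$bA$, we get a locally split injection $F_*\cO_Y(qjA)\to\cO_Y(bA)^{\oplus r}$.
It sends $s$ to a tuple of sections $s_i\in H^0(U,bA)$. Near the centre of $v$, trivialize
$A$ and choose a splitting. We find $s=\sum h_is_i^q$ with $h_i$ regular, and
\eqref{e_pole} follows.

Suppose that $k$ has characteristic zero, and let $q$ be arbitrary. Choose an integer $m$
such that $\Delta=\operatorname{div}(s)+qmD$ is effective, and let $\cJ=\cJ(\Delta/q)$ be the
multiplier ideal. Since $\Delta/q\equiv jA+mD$, the sheaf $\cO_Y(bA+mD)\otimes\cJ$ is
globally generated, by Nadel vanishing and regularity, \cite[9.4.26]{Laz04}. Its sections
restrict to elements of $H^0(U,bA)$, so $v(\cJ)-mv(D)\geq-b\phi_b(v)$. By subadditivity,
\cite{DEL00}, we have $\cO_Y(-\Delta)=\cJ(\Delta)\subset\cJ^q$. Hence
$v(s)+qmv(D)\geq qv(\cJ)$, which gives \eqref{e_pole}.
\end{proof}

The poles of the sections in the finite dimensional space $H^0(U,(t+1)A)$ are bounded by a
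multiple of $D$. So, by the lemma with $b=t+1$, we may replace $D$ by a multiple and assume
that $\phi(v)\leq v(D)$ for all $v$. Having done so, we fix an integer $\lambda\geq1$ such
that $\lambda A+D$ and $\lambda A-D$ are nef.

Now $H^0(U,jA)=H^0(Y,j(A+D))$. Let $\mathfrak b_j$ be the base ideal of $|j(A+D)|$, which is
trivial on $U$, and let $Y_j\to Y$ be its normalized blow up. Write the moving part of this
linear system on $Y_j$ as $jP_j$, where
\[
P_j=A+N_j.
\]
The $\mathbb Q$-divisor $P_j$ is nef. On any normal alteration of $Y_j$, the coefficient in
$N_j$ of a prime divisor $E$ is $\phi_j(\operatorname{ord}_E)$.

Let $b\geq a>t$. By Lemma \ref{l_uniform}, both $\phi_a$ and $\phi_b$ lie between
$(1-t/a)\phi$ and $\phi$. So on any normal alteration of $Y$ dominating $Y_a$ and $Y_b$,
\begin{equation}\label{e_close}
0\leq N_a,N_b\leq D\qquad\text{and}\qquad-\frac taD\leq N_b-N_a\leq\frac taD.
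\end{equation}

\subsection{Orthogonality}
The following is a case of the orthogonality estimate of \cite{BDPP13}. We include the
argument since we need it in all characteristics.

\begin{lemma}\label{l_orthogonal}
$P_b^{n-1}\cdot D\to0$ as $b\to\infty$.
\end{lemma}
\begin{proof}
Let $0<\tau\leq1$ be rational. For $m$ sufficiently divisible, a section of $m(P_b+\tau D)$
on $Y_b$ is an element of $H^0(U,mA)$. By Lemma \ref{l_uniform} its poles are bounded by
$m\frac b{b-t}N_b$. Therefore
\[
\vol(P_b+\tau D)\leq\vol\Big(A+\frac b{b-t}N_b\Big)\leq\Big(\frac b{b-t}\Big)^nP_b^n.
\]
The divisors $P_b$, $A$ and $\lambda A+D$ are nef, and subtracting any of them from
$2\lambda A$ leaves a pseudo-effective class. So their mixed intersection numbers are bounded
independently of $b$. Siu's inequality for $L=P_b+\tau(\lambda A+D)$ and $M=\tau\lambda A$
now gives
\[
\vol(P_b+\tau D)\geq P_b^n+n\tau P_b^{n-1}\cdot D-c\tau^2,
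\]
with $c$ independent of $b$ and $\tau$. Thus $\limsup_b nP_b^{n-1}\cdot D\leq c\tau$,
and $\tau$ was arbitrary.
\end{proof}

\section{Integration by parts on the boundary}\label{s_parts}

In this section $W$ is a normal $\mathbb Q$-factorial projective variety of dimension
$n\geq2$ and $D=\sum D_i$, where the $D_i$ are positive multiples of distinct prime divisors.
For a real function $f=(f_i)$ on the set of indices, write $[f]=\sum f_iD_i$.
Functions are multiplied pointwise.

\begin{defn}
Let $\omega$ be a product of $n-2$ nef classes and put $w_{ij}=D_i\cdot D_j\cdot\omega$,
so that $w_{ij}\geq0$ for $i\neq j$. The {\bf Dirichlet form} of $\omega$ is
\[
\cE_\omega(f,g)=\sum_{i<j}w_{ij}(f_i-f_j)(g_i-g_j).
\]
\end{defn}

Expanding both sides, one checks that
\begin{equation}\label{e_green}
[f]\cdot[g]\cdot\omega=[fg]\cdot D\cdot\omega-\cE_\omega(f,g).
\end{equation}
Suppose from now on that $A$ is a class such that $\lambda A\pm D$ are nef, where
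$\lambda>0$. Then
\begin{equation}\label{e_potential}
\big|[f]\cdot D\cdot\omega\big|\leq\lambda\,[\,|f|\,]\cdot A\cdot\omega.
\end{equation}

The next lemma is a discrete form of a familiar estimate for bounded plurisubharmonic
weights, compare \cite{DF83}. What matters for us is that its constants do not depend on $W$.

\begin{lemma}\label{l_parts}
Let $P,P'$ be nef classes with $P'-P\equiv[\psi]$, where $|\psi|\leq\epsilon\leq1$.
For a function $f$ put
\[
\alpha=[f^2]\cdot A\cdot\omega,\qquad e=\cE_\omega(f,f),\qquad
m=[f^2]\cdot(\lambda A+P+P')\cdot\omega.
\]
\begin{enumerate}
\item We have $\big|[f^2]\cdot(P'-P)\cdot\omega\big|\leq6\sqrt\epsilon\,(e+m)$.
\item If $P=A$, then $[f^2]\cdot P'\cdot\omega\leq3(\lambda+1)\alpha+16e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put
\[
J=\sum_{i<j}w_{ij}\frac{f_i^2+f_j^2}2(\psi_i-\psi_j)^2,\qquad
K=\sum_{i<j}w_{ij}\,|f_i^2-f_j^2|\,|\psi_i-\psi_j|.
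\]
By Cauchy--Schwarz, $K\leq2\sqrt{eJ}$. The identity
\[
f_i^2\psi_i-f_j^2\psi_j
=\frac{f_i^2+f_j^2}2(\psi_i-\psi_j)+\frac{\psi_i+\psi_j}2(f_i^2-f_j^2)
\]
shows that $J\leq\cE_\omega(f^2\psi,\psi)+\epsilon K$. By \eqref{e_green},
\eqref{e_potential} and the nefness of $P$ and $P'$,
\[
\cE_\omega(f^2\psi,\psi)
=[f^2\psi^2]\cdot D\cdot\omega-[f^2\psi]\cdot(P'-P)\cdot\omega\leq\epsilon m.
\]
Hence $J\leq\epsilon m+2\epsilon\sqrt{eJ}\leq\epsilon m+J/2+2\epsilon^2e$. This gives
$J\leq2\epsilon m+4\epsilon^2e$, and so $K\leq4\epsilon e+2\sqrt{2\epsilon em}$.
Applying \eqref{e_green} and \eqref{e_potential} once more,
\begin{equation}\label{e_parts}
\big|[f^2]\cdot(P'-P)\cdot\omega\big|\leq\epsilon\lambda\alpha+K
\leq\epsilon\lambda\alpha+4\epsilon e+2\sqrt{2\epsilon em}.
\end{equation}
Since $\lambda\alpha\leq m$ and $2\sqrt{em}\leq e+m$, item (1) follows.

For (2), put $x=[f^2]\cdot P'\cdot\omega$, so that $m=(\lambda+1)\alpha+x$. Use
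\eqref{e_parts} with $\epsilon=1$, together with $2\sqrt{2em}\leq m/2+4e$. We obtain
$x\leq\frac32(\lambda+1)\alpha+8e+x/2$, as required.
\end{proof}

\section{The negativity theorem}\label{s_negativity}

We return to the notation of Section \ref{s_poles}. Put
\[
\delta=\frac1{2n(\lambda+2)},\qquad\theta=1+\frac1\delta,
\]
and fix an integer $a>t$ so large that
\begin{equation}\label{e_choice}
6n\,\theta^{n-2}(40\lambda+6)\sqrt{t/a}\leq\frac12.
\end{equation}
For $b>a$ let $Y'$ be the normalized blow up of $\mathfrak b_a\mathfrak b_b$.
It dominates $Y_a$ and $Y_b$. On $Y'$ set
\[
Q=P_a+A,\qquad H=P_b+\delta Q,\qquad H_0=P_a+\delta Q.
\]
The systems $|A|$, $|aP_a|$ and $|bP_b|$ together define a finite morphism on $Y'$, so $H$ is
ample. The divisor $H_0$ comes from $Y_a$ and does not depend on $b$. Note that
\begin{equation}\label{e_dominate}
H-P_b,\qquad\theta H-A,\qquad\theta H-H_0\qquad\text{are nef.}
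\end{equation}

Let $\mu:W\to Y'$ be a normal $\mathbb Q$-factorial alteration which is purely inseparable on
function fields. We divide all intersection numbers on $W$ by $\deg\mu$. Write $D=\sum D_i$
on $W$ as in Section \ref{s_parts}, and let $I$ be the set of indices with
$\dim\mu(D_i)\geq n-2$. The class $D_i\cdot H^{n-2}$ is that of a non-zero effective
$1$-cycle if $i\in I$, and is zero otherwise.

\subsection{The numerical statement}

\begin{proposition}\label{p_matrix}
For $b\gg0$ the matrix $(D_i\cdot D_j\cdot H^{n-2})_{i,j\in I}$ is negative definite.
\end{proposition}
\begin{proof}
Suppose that it is not. We will bound $P_b^{n-1}\cdot D$ from below by a positive constant
independent of $b$. By Lemma \ref{l_orthogonal} this can happen for only finitely many $b$.

Take $f$ as in Lemma \ref{l_matrix}(1), extend it by zero outside $I$, and put
$\gamma=[f]\cdot H^{n-2}$. This is a non-zero effective class. It is non-negative on each
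$D_i$ by the choice of $f$. It is non-negative on every other prime divisor as well, since
such a divisor meets $[f]$ properly. As $A$ is big on $W$, it follows that
$\gamma\cdot A>0$, and we rescale $f$ so that
\[
\gamma\cdot A=1.
\]

\medskip\noindent
{\it Step 1. We have $[f]\cdot P_b^{n-1}\geq\frac12$.}
By \eqref{e_close}, $\gamma\cdot P_b\geq1$ and
$\gamma\cdot Q\leq\gamma\cdot(2A+D)\leq\lambda+2$. Since $H-P_b=\delta Q$ is nef,
\[
\gamma\cdot P_b-[f]\cdot P_b^{n-1}
=\delta\sum_{l=0}^{n-3}[f]\cdot Q\cdot H^l\cdot P_b^{n-2-l}
\leq n\delta\,\gamma\cdot Q\leq\frac12.
\]

\medskip\noindent
{\it Step 2. The energy of $f$.}
Put $\alpha=[f^2]\cdot A\cdot H^{n-2}$. Since $\gamma\cdot[f]\geq0$, equations
\eqref{e_green} and \eqref{e_potential} give
\begin{equation}\label{e_energy}
\cE_{H^{n-2}}(f,f)\leq\lambda\alpha.
\end{equation}
By \eqref{e_close} we may apply Lemma \ref{l_parts}(2) with $P'=P_a$ and with $P'=P_b$.
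Hence
\begin{equation}\label{e_mass}
[f^2]\cdot P_j\cdot H^{n-2}\leq(19\lambda+3)\alpha\qquad\text{for }j=a,b.
\end{equation}

\medskip\noindent
{\it Step 3. We have $\alpha\leq2\,[f^2]\cdot A\cdot H_0^{n-2}$.}
For $0\leq l\leq n-3$ put $\omega_l=A\cdot H^l\cdot H_0^{n-3-l}$. As $H-H_0=P_b-P_a$,
\begin{equation}\label{e_telescope}
\alpha-[f^2]\cdot A\cdot H_0^{n-2}=\sum_{l=0}^{n-3}[f^2]\cdot(P_b-P_a)\cdot\omega_l.
\end{equation}
By \eqref{e_dominate}, $\theta^{n-2}H^{n-2}-\omega_l$ is a sum of products of nef classes.
So \eqref{e_energy} and \eqref{e_mass} imply
\[
\cE_{\omega_l}(f,f)+[f^2]\cdot(\lambda A+P_a+P_b)\cdot\omega_l
\leq\theta^{n-2}(40\lambda+6)\alpha.
\]
By \eqref{e_close}, Lemma \ref{l_parts}(1) applies to $P=P_a$ and $P'=P_b$ with
$\epsilon=t/a$. In view of \eqref{e_choice}, the right hand side of \eqref{e_telescope} is at
most $\alpha/2$.

\medskip\noindent
{\it Step 4. The number $\alpha$ is bounded independently of $b$.}
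Put $\sigma_i=D_i\cdot A\cdot H_0^{n-2}\geq0$. Both $A$ and $H_0$ come from $Y_a$, so
$\sigma_i=0$ unless $D_i$ dominates a prime divisor $E$ of $Y_a$. Since $k(W)/k(Y)$ is purely
inseparable, only one prime divisor of $W$ dominates $E$, and the projection formula gives
\[
\sigma_i=\operatorname{ord}_E(D)\;E\cdot A\cdot H_0^{n-2},
\]
computed on $Y_a$. Thus every non-zero $\sigma_i$ is at least some $\sigma>0$ which does not
depend on $b$. By \eqref{e_dominate},
$\sum f_i\sigma_i\leq\theta^{n-2}\gamma\cdot A=\theta^{n-2}$. So Step 3 yields
\[
\alpha\leq2\sum f_i^2\sigma_i\leq\frac2\sigma\Big(\sum f_i\sigma_i\Big)^2
\leq\frac{2\theta^{2n-4}}\sigma.
\]

\medskip
To conclude, apply Cauchy--Schwarz with the non-negative weights $D_i\cdot P_b^{n-1}$.
By Step 1, \eqref{e_dominate}, \eqref{e_mass} and Step 4,
\[
\frac14\leq\big([f^2]\cdot P_b^{n-1}\big)\big(D\cdot P_b^{n-1}\big)
\leq(19\lambda+3)\frac{2\theta^{2n-4}}\sigma\,D\cdot P_b^{n-1}.
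\]
This is the required lower bound.
\end{proof}

\subsection{Passing to a surface}

\begin{proof}[Proof of Theorem \ref{t_negativity}]
Fix $b$ as in Proposition \ref{p_matrix}, and take $Y'$, $H$ and $W$ as above.
By Lemma \ref{l_matrix}(2) there is a $\mathbb Q$-divisor $G=\sum_{i\in I}u_iD_i$, with all
$u_i>0$, such that $G\cdot D_i\cdot H^{n-2}=-1$ for $i\in I$.

For $m$ large and divisible, the members of $|mH|$ containing $\Sigma$ embed $Y'-\Sigma$.
By Bertini's theorem $T-\Sigma$ and its preimage in $W$ are irreducible surfaces. Every
component of $T$ has dimension at least $2$, so $T$ is irreducible. Let $T_W\subset W$ be the
closure of the preimage of $T-\Sigma$. It does not meet $D_i$ for $i\notin I$.

We claim that for $i\in I$ the class of each curve in $T_W\cap D_i$ is a positive multiple of
$D_i\cdot H^{n-2}$. If $\dim\mu(D_i)=n-1$, the intersection is irreducible by Bertini's
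theorem. Suppose that $\dim\mu(D_i)=n-2$. Then the intersection is a union of fibres over
general points of $\mu(D_i)$. Normalize the support of $D_i$ and take the Stein factorization
of its map to $\mu(D_i)$. Over a dense open subset of the base, the fibres form a flat family
of irreducible curves, so their classes are proportional. This proves the claim.
In particular $G$ is negative on every curve in $T_W\cap D$.

Let $\widetilde T$ be a resolution of $T$, and let $S$ be a resolution of $T_W$ which maps to
$\widetilde T$. Pulling back divisors to $S$ is injective and multiplies the intersection
form by a positive number. So it is enough to show that the preimage $B\subset S$ of $D$ is
negative definite.

The divisor $G|_S$ is effective with support $B$. It is negative on the components of $B$
which are not contracted in $W$, and zero on the others. Use \eqref{e_green} on $S$, with
$G|_S$ in place of $D$. Any real divisor supported on $B$ has the form $[g]$, and
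\[
[g]^2=[g^2]\cdot G-\cE(g,g)\leq0.
\]
If equality holds, then $[g]$ is supported on curves contracted in $W$. It is then orthogonal
to a big and nef divisor, so $[g]\equiv0$ by the Hodge index theorem. Moreover
$\cE(g,g)=0$ implies $\cE(|g|,|g|)=0$, so the same argument applies to the effective divisor
$[\,|g|\,]$. Hence $g=0$.
\end{proof}

\section{Producing complete curves}

\begin{lemma}\label{l_surface}
Let $B$ be a negative definite curve on a smooth projective surface $S$, and let
$\Sigma\subset S-B$ be finite. There is a big and nef Cartier divisor $P$, of degree zero on
each component of $B$, with the following properties.
\begin{enumerate}
\item For some Cartier divisor $R$ and all $l\geq0$, a general member of $|lP+R|$ containing
$\Sigma$ is integral.
\item If $k=\Fp$, then for $l\gg0$ a general member of $|lP|$ containing $\Sigma$ is integral
and disjoint from $B$, and these members cover a dense subset of $S$.
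\end{enumerate}
\end{lemma}
\begin{proof}
If $k=\Fp$, contract $B$ by Artin's theorem and let $P$ be the pull back of a very ample
divisor. Then (2) follows from Bertini's theorem.

Over other fields, Lemma \ref{l_matrix}(2) lets us add to an ample divisor an effective
$\mathbb Q$-divisor supported on $B$, so that the sum has degree zero on each component of
$B$. The sum is big and nef, and we let $P$ be an integral multiple of it.

For (1), take $R=R_1+R_2$, where $R_1$ is given by Fujita's theorem and the members of
$|R_2|$ containing $\Sigma$ embed $S-\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_complete}]
A pseudoconcave curve is complete, so let $\dim U\geq2$. Write $U$ as the complement of an
effective Cartier divisor in a projective variety. Let $Y$ be a smooth alteration of this
variety and let $D$ be the pull back of the divisor. By Lemma \ref{l_concave}, $Y-D$ is
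pseudoconcave.

Lift the given points to $Y$ and apply Theorem \ref{t_negativity}. We obtain a smooth
projective surface $S$, a negative definite curve $B$, and a morphism $S-B\to U$ whose image
is a surface containing the given points. Lift them to $S$, and take the image of a curve as
in Lemma \ref{l_surface}(2).
\end{proof}

\begin{example}\label{e_cubic}
The following classical surface shows that the field matters. Let $Y$ be the blow up of
$\mathbb P^2_{\mathbb C}$ at ten very general points of a smooth cubic, and let $D$ be the
strict transform of the cubic. Since $D^2=-1$, the complement of $D$ is pseudoconcave.
It contains no complete curve, because the restriction map from $\operatorname{Pic}(Y)$ to
$\operatorname{Pic}(D)$ is injective.
\end{example}

\section{Curves with ample normal bundle}

\subsection{Sections and divisors near the curve}
We start with the count of sections which underlies Hartshorne's theorem on formal
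functions, \cite[\S6]{Har68}.

\begin{lemma}\label{l_sections}
Let $V$ be a smooth variety of dimension $n\geq2$ and let $C\subset V$ be a smooth
irreducible projective curve with ample normal bundle $N$. There is a constant $c>0$ with the
following property. Let $L$ be a line bundle on an open neighbourhood $V'$ of $C$ with a
non-zero section $s$, and put $d=L\cdot C$. Then
\[
0\leq\operatorname{mult}_C(s)\leq cd\qquad\text{and}\qquad h^0(V',L)\leq c(d+1)^n.
\]
\end{lemma}
\begin{proof}
We first find $c$ such that, for every line bundle $M$ on $C$ and every $i\geq0$,
\begin{equation}\label{e_sym}
H^0(C,\Sym^iN^*\otimes M)\neq0\quad\Longrightarrow\quad i\leq c\deg M.
\end{equation}
Fix $x\in C$ and a rational $\eta>0$ such that the twist of $N$ by $-\eta x$ is nef.
In characteristic zero the twist of $\Sym^iN$ by $-i\eta x$ is nef too, and
$c=1/\eta$ works.

In characteristic $p$, let $F$ be an iterate of Frobenius on $C$ of degree $q>2g(C)/\eta$.
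Every invertible quotient of $F^*N$ has degree at least $q\eta$. By Serre duality
$H^1(C,F^*N(-x-y))=0$ for all $y\in C$, so $F^*N(-x)$ is globally generated. Thus $F^*N^*$ is
a subbundle of a sum of copies of $\cO(-x)$, and $F^*\Sym^iN^*$ is a subbundle of a sum of
copies of $\cO(-ix)$. So $c=q$ works.

Now filter $H^0(V',L)$ by the order of vanishing along $C$. The $i$-th graded piece injects
into $H^0(C,\Sym^iN^*\otimes L)$, and the first assertion follows from \eqref{e_sym}.
Applying \eqref{e_sym} to $L|_C(-(d+1)x)$ shows that this space has dimension at most
$(d+1)\binom{i+n-2}{n-2}$. Sum over $i\leq cd$ and enlarge $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c_subvariety}]
We may assume $\dim U\geq2$. A smooth complete intersection curve in the subvariety has ample
normal bundle in $U$, since an extension of ample bundles is ample. So $U$ is pseudoconcave
by Lemma \ref{l_sections}, and Theorem \ref{t_complete} applies.
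\end{proof}

From here on $X$ and $C$ are as in the introduction, $n=\dim X$, and $A$ is a very ample
divisor on $X$. We write $\deg L=L\cdot A^{n-1}$. The next lemma is close to results of
\cite{Ott16} and \cite{Lau18} in characteristic zero. We give a proof which works over any
$k$.

\begin{lemma}\label{l_divisors}
Only finitely many prime divisors $E_1,\dots,E_s$ of $X$ are disjoint from $C$. There is a
constant $c$ such that every other prime divisor $E$ satisfies $\deg E\leq c\,E\cdot C$.
\end{lemma}
\begin{proof}
Let $|L|$ be a non-empty linear system without fixed components, and let $M$ be its moving
part on the normalized blow up of its base ideal. Put $j=L\cdot C+1$, which is positive by
Lemma \ref{l_sections}. Then
\[
j^{n-1}\deg L=j^{n-1}A^{n-1}\cdot M\leq(jA+M)^n\leq\vol(jA+L).
\]
By Lemma \ref{l_sections} the last term is at most $c_1j^n$, with $c_1$ independent of $L$.
So
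\begin{equation}\label{e_mobile}
\deg L\leq c_1(L\cdot C+1).
\end{equation}

We claim that the prime divisors $E$ with $\deg E>c_1E\cdot C$ are linearly independent in
$N^1(X)_{\mathbb Q}$. If not, there are non-zero effective integral combinations $G\equiv G'$
of them without common components. Let $R$ be as in Fujita's theorem. Both $R$ and
$R+m(G-G')$ are base point free, so the base locus of $|mG+R|$ lies in $G\cap G'$.
Apply \eqref{e_mobile} to $mG+R$ and let $m\to\infty$. We get $\deg G\leq c_1G\cdot C$,
a contradiction.

So these divisors are finite in number, and they include all the prime divisors disjoint
from $C$. It remains to see that $E\cdot C>0$ whenever $E$ meets $C$. This is clear if
$C\not\subset E$, and it follows from the multiplicity bound of Lemma \ref{l_sections} if
$C\subset E$.
\end{proof}

\subsection{Prescribing the numerical class}
Let $Z\subset X-C$ be a closed subset of $X$ containing $E_1,\dots,E_s$, and put $U=X-Z$.
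Let $C^\perp\subset N^1(X)_{\mathbb Q}$ be the hyperplane of classes of degree zero on $C$,
and let $\Lambda\subset C^\perp$ be the span of the $E_i$. Choose Cartier divisors
$M_1,\dots,M_r$ whose classes lie in $C^\perp$ and give a basis of $C^\perp/\Lambda$.
For $\chi\in\mathbb Z^r$ write $M_\chi=\sum\chi_iM_i$, and let
\[
U'=\operatorname{Spec}_U\bigoplus_{\chi\in\mathbb Z^r}\cO_U(M_\chi).
\]
This is a $\mathbb G_m^r$-torsor over $U$, on which every $M_i$ becomes trivial.

\begin{lemma}\label{l_torsor}
The variety $U'$ and all of its alterations are pseudoconcave.
\end{lemma}
\begin{proof}
Since $U'\to U$ is affine, $A$ is ample on $U'$, and
\[
H^0(U',jA)=\bigoplus_\chi H^0(U,jA+M_\chi).
\]
Each summand is finite dimensional by Lemma \ref{l_sections}. By Lemma \ref{l_concave} it
suffices to show that, for fixed $j$, only finitely many of them are non-zero.

Take a non-zero section of $jA+M_\chi$ on $U$, and let $G$ be the closure in $X$ of its
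divisor. Then $G\equiv jA+M_\chi$ modulo $\Lambda$, so $G\cdot C=jA\cdot C$. No $E_i$ is a
component of $G$, so $\deg G$ is bounded by Lemma \ref{l_divisors}. Effective classes of
bounded degree form a bounded subset of $N^1(X)_{\mathbb R}$. As the $M_i$ are independent
modulo $\Lambda$, this bounds $\chi$.
\end{proof}

\begin{proposition}\label{p_class}
Let $\Sigma\subset U$ be finite. There are a smooth projective surface $S$, a morphism
$h:S\to X$ with two dimensional image, and a negative definite curve $B\subset S$, possibly
empty, such that
\begin{enumerate}
\item $\Sigma\subset h(S-B)\subset U$, and
\item if $P$ is a big and nef divisor on $S$ of degree zero on each component of $B$, then
$h_*P\equiv mC$ for a rational number $m>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $U'$ as the complement of an effective Cartier divisor in a projective variety mapping
to $X$. Let $Y$ be a smooth alteration of this variety, and let $D$ be the pull back of the
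divisor. Lift $\Sigma$ to $Y-D$. By Lemma \ref{l_torsor} we may apply
Theorem \ref{t_negativity}. Let $S$ be a resolution of the resulting surface $T$, and let $B$
be the preimage of $D$. Then (1) holds. Since $T$ is an intersection of ample divisors on a
variety which surjects onto $X$, we have $(h^*A)^2>0$, so $h(S)$ is a surface.

The line bundles $h^*M_i$ and $h^*E_j$ are trivial on $S-B$. They are therefore represented
by divisors supported on $B$, and have degree zero against $P$. So $h_*P$ is orthogonal to
$C^\perp$, which means that $h_*P\equiv mC$. Finally $m>0$, because $P\cdot h^*A>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_hartshorne}]
The first assertion is part of Lemma \ref{l_divisors}. Take $S$, $h$ and $B$ from
Proposition \ref{p_class}, lift $\Sigma$ to $S-B$, and let $P$ be as in
Lemma \ref{l_surface}. For $l\gg0$, let $\Gamma$ be the image of a general member of $|lP|$
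through the lifted points. It is irreducible, contains $\Sigma$ and avoids $Z$, and its class
is a positive multiple of $[C]$.

The dimension of this linear system grows quadratically in $l$. A given curve in $X$ is the
image of only finitely many integral curves in $S$, so the curves $\Gamma$ form a family of
the same dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_complex}]
Choose a model of $X$ over a countable algebraically closed field $k_0\subset\mathbb C$, and
a point $x\in X(\mathbb C)$ outside $Z=\bigcup E_i$ lying over the generic point of the model.
Apply Proposition \ref{p_class} with $\Sigma=\{x\}$, and then Lemma \ref{l_surface}(1).
Replacing $P$ by a multiple, we may assume that $h_*P\equiv mC$ with $m$ an integer.
Put $\beta=h_*R$.

For each $l\geq0$ we obtain a morphism from an integral projective curve to $X$, of class
$lm[C]+[\beta]$, whose image contains $x$. Spread it out to a flat family of integral curves
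over a $k_0$-variety. By the choice of $x$ the total space dominates the model of $X$, and
base change to $\mathbb C$ gives the required family.
\end{proof}

\begin{remark}\label{r_totaro}
For every $p$, Totaro has constructed a smooth curve $C$ with $C^2=0$ on a smooth projective
surface over $\Fp$, no multiple of which moves in its linear system,
\cite[Theorem 6.1]{Tot09}. Numerically equivalent divisors over $\Fp$ are
$\mathbb Q$-linearly equivalent. So no other irreducible curve on this surface has class
proportional to $[C]$, and Theorem \ref{t_hartshorne} fails for nef normal bundles.
\end{remark}

\begin{thebibliography}{BDPP13}

\bibitem[Art62]{Art62} M. Artin,
\emph{Some numerical criteria for contractability of curves on algebraic surfaces},
Amer. J. Math. 84 (1962).

\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell,
\emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative
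Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[BFJ16]{BFJ16} S. Boucksom, C. Favre and M. Jonsson,
\emph{Singular semipositive metrics in non-Archimedean geometry},
J. Algebraic Geom. 25 (2016).

\bibitem[CF90]{CF90} F. Campana and H. Flenner,
\emph{A characterization of ample vector bundles on a curve}, Math. Ann. 287 (1990).

\bibitem[DEL00]{DEL00} J.-P. Demailly, L. Ein and R. Lazarsfeld,
\emph{A subadditivity property of multiplier ideals}, Michigan Math. J. 48 (2000).

\bibitem[DF83]{DF83} H. Donnelly and C. Fefferman,
\emph{$L^2$-cohomology and index theorem for the Bergman metric},
Ann. of Math. 118 (1983).

\bibitem[dJ96]{dJ96} A. J. de Jong,
\emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[FL82]{FL82} W. Fulton and R. Lazarsfeld,
\emph{Positivity and excess intersection}, in Enumerative geometry and classical algebraic
geometry, Progr. Math. 24, Birkh\"auser, 1982.

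\bibitem[Fuj83]{Fuj83} T. Fujita,
\emph{Vanishing theorems for semipositive line bundles}, in Algebraic geometry
(Tokyo/Kyoto, 1982), Lecture Notes in Math. 1016, Springer, 1983.

\bibitem[Har68]{Har68} R. Hartshorne,
\emph{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968).

\bibitem[Har70]{Har70} R. Hartshorne,
\emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[Jou83]{Jou83} J.-P. Jouanolou,
\emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem[Lau18]{Lau18} C.-C. Lau,
\emph{Numerical dimension and locally ample curves}, Doc. Math. 23 (2018).

\bibitem[Lau19]{Lau19} C.-C. Lau,
\emph{On nef subvarieties}, Adv. Math. 353 (2019).

\bibitem[Laz04]{Laz04} R. Lazarsfeld,
\emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[MB89]{MB89} L. Moret-Bailly,
\emph{Groupes de Picard et probl\`emes de Skolem I, II},
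Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[Mus13]{Mus13} M. Musta\c{t}\u{a},
\emph{The non-nef locus in positive characteristic}, in A celebration of algebraic geometry,
Clay Math. Proc. 18, Amer. Math. Soc., 2013.

\bibitem[Nak04]{Nak04} N. Nakayama,
\emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[Ott16]{Ott16} J. C. Ottem,
\emph{On subvarieties with ample normal bundle}, J. Eur. Math. Soc. 18 (2016).

\bibitem[Pet12]{Pet12} T. Peternell,
\emph{Compact subvarieties with ample normal bundles, algebraicity, and cones of cycles},
Michigan Math. J. 61 (2012).

\bibitem[Rum89]{Rum89} R. Rumely,
\emph{Capacity theory on algebraic curves}, Lecture Notes in Math. 1378, Springer, 1989.

\bibitem[Tot09]{Tot09} B. Totaro,
\emph{Moving codimension-one subvarieties over finite fields}, Amer. J. Math. 131 (2009).

\bibitem[Wu26]{Wu26} J. Wu,
\emph{Movable curves and ample normal bundles}, arXiv:2610.33724.

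\end{thebibliography}

\end{document}
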